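\documentclass[12pt]{amsart}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{claim}{Claim}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}

\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\cU{\mathcal U}
\def\cV{\mathcal V}
\def\cR{\mathcal R}
\def\cF{\mathcal F}
\def\Diff{\operatorname{Diff}^1(M)}
\def\inte{\operatorname{int}}

\begin{document}

\title[Homoclinic classes with non-empty interior]{Homoclinic classes with non-empty interior for $C^1$ generic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
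We consider $C^1$ generic diffeomorphisms of a closed connected manifold of any dimension. We prove that such a diffeomorphism is transitive as soon as its non-wandering set has non-empty interior, as conjectured by Abdenur, Bonatti and D\'iaz. More generally, a homoclinic class that is Lyapunov stable for both the diffeomorphism and its inverse is the whole manifold. Both results come from a covering criterion for chain classes, which uses no hyperbolicity beyond that of one periodic orbit.
\end{abstract}

\maketitle

\section{Introduction}

The long-term behavior of a dynamical system takes place on its recurrent part, and one of the first things to ask is how large this part can be.

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge 2$, and let $\Diff$ be the space of its $C^1$ diffeomorphisms with the $C^1$ topology. A property is \emph{generic} if it holds on a residual subset of $\Diff$. We write $\Omega(f)$ for the non-wandering set of $f$, and call $f$ \emph{transitive} if it has a dense forward orbit. For hyperbolic diffeomorphisms there is a classical alternative: either $\Omega(f)$ is nowhere dense, or $f$ is transitive.

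Without hyperbolicity the alternative fails. A diffeomorphism can be the identity on a ball and have a sink elsewhere. In 2004, Abdenur, Bonatti and D\'iaz \cite{ABD04} proposed that all such examples are exceptional.

\begin{conjecture}
A generic $f\in\Diff$ whose non-wandering set has non-empty interior is transitive.
\end{conjecture}

Their work, together with that of Bonatti and Crovisier \cite{BC04}, turns this into a problem about a single homoclinic class.

\begin{theorem}[\cite{ABD04,BC04}]
If $f$ is generic and $\Omega(f)$ has non-empty interior, then some homoclinic class has non-empty interior. This class is Lyapunov stable for both $f$ and $f^{-1}$.
\end{theorem}

This raises a stronger question, studied by Potrie \cite{Po10}: for generic $f$, must a homoclinic class that is Lyapunov stable in both directions be the whole manifold? The presence of a periodic orbit matters here. Bonatti and D\'iaz \cite{BD02} found locally generic diffeomorphisms with aperiodic Cantor sets that are Lyapunov stable in both directions.

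We settle both problems in every dimension:
\begin{itemize}
\item the conjecture of Abdenur, Bonatti and D\'iaz is true;
\item for generic $f$, a homoclinic class that is Lyapunov stable for $f$ and $f^{-1}$ is equal to $M$.
\end{itemize}

\subsection{Statement of main results}

Our first result is the conjecture itself.

\begin{theoremalph}\label{TheoA}
There is a residual set $\cR\subset\Diff$ such that for every $f\in\cR$, either $\Omega(f)$ is nowhere dense, or $M$ is a homoclinic class and $f$ is transitive.
\end{theoremalph}

Generic transitive diffeomorphisms are topologically mixing, by Abdenur and Crovisier \cite{AC12}. So a generic diffeomorphism either is topologically mixing or has an open and dense set of wandering points.

Let $p$ be a hyperbolic periodic point. We write $W^s(p)$ and $W^u(p)$ for the stable and unstable manifolds of its \emph{orbit}. The \emph{homoclinic class} $H(p)$ is the closure of the set of their transverse intersections. It is a transitive invariant set. A compact invariant set $\Lambda$ is \emph{Lyapunov stable} for $f$ if every neighborhood of $\Lambda$ contains all forward iterates of some smaller neighborhood. Its forward and backward \emph{basins} are
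$$
\{x\in M:\omega(x)\subset\Lambda\}\quad\text{and}\quad\{x\in M:\alpha(x)\subset\Lambda\}.
$$

\begin{theoremalph}\label{TheoB}
There is a residual set $\cR\subset\Diff$ such that for every $f\in\cR$ and every periodic point $p$ of $f$, the following are equivalent:
\begin{enumerate}
\item $H(p)=M$;
\item $H(p)$ has non-empty interior;
\item neither of the two basins of $H(p)$ is meager;
\item $H(p)$ is Lyapunov stable for both $f$ and $f^{-1}$;
\item $H(p)$ contains $W^s(p)\cup W^u(p)$.
\end{enumerate}
\end{theoremalph}

The implications from each item to the next are known, and the new part is that the last item implies the first. It comes from a covering criterion, which has a version for arbitrary diffeomorphisms. Call a hyperbolic periodic point $p$ \emph{sealed} if $W^s(p)\cup W^u(p)$ is contained in the chain class of $p$ (see \S\ref{notation}). Call it \emph{robustly sealed} if its continuation $p_g$ is sealed for every $g$ in a $C^1$ neighborhood of $f$.

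\begin{theoremalph}\label{TheoC}
If $f\in\Diff$ has a robustly sealed hyperbolic periodic point, then $M$ is a single chain class of $f$.
\end{theoremalph}

The closest earlier results that we know are the following.
\begin{itemize}
\item Abdenur, Bonatti and D\'iaz \cite{ABD04} proved the conjecture for tame diffeomorphisms, and for partially hyperbolic ones with both a strong stable and a strong unstable bundle. They also showed that a generic homoclinic class with non-empty interior has a dominated splitting.
\smallskip
\item Abdenur, Bonatti, Crovisier and D\'iaz \cite{ABCD05} proved it on surfaces.
\smallskip
\item Potrie and Sambarino \cite{PS10} showed that a one-dimensional extremal bundle of such a class is uniformly hyperbolic. This gives the conjecture when both extremal bundles are one-dimensional.
\smallskip
\item Potrie \cite{Po10} proved that a generic homoclinic class that is Lyapunov stable in both directions has a dominated splitting. He deduced that it is the whole manifold when $d=2$, and that it has non-empty interior when $d=3$.
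\end{itemize}
These works proceed by finding some form of hyperbolicity on the class. Our proof does not use any invariant splitting.

Our argument resembles in outline the proof of the basin covering criterion of Mi and Cao \cite[Theorem C]{MC23}. To show that a point lies in the basin of a physical measure, they use two steps. First, a hypothesis on its limit measures forces its orbit to have \emph{entrance times} in a specially chosen neighborhood of a Pesin block. Second, a uniform estimate shows that a definite part of whatever enters at such a time is \emph{captured} by a basin. Our argument has two analogous steps for chain classes, where the measure-theoretic estimates of \cite{MC23} are not available and are not used. Limit sets take the place of limit measures, and a cube in one of Pugh's charts takes the place of the Pesin block. Entrance times exist because otherwise a perturbation in the cube would unseal $p$. Capture is a single small jump of a pseudo-orbit.

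The main point is that our two steps can be repeated on concentric cubes, growing by $\delta$ each time. This works because jumps of size $3\delta$ in a cube can be realized by a perturbation that extends less than $\delta$ beyond it. Any orbit that meets the perturbed region is therefore close enough to be captured. Using both time directions, we cover a cube whose size does not depend on $\delta$.

We do not know whether Theorem \ref{TheoB} remains true with ``positive Lebesgue measure'' in place of ``non-empty interior''.

\subsection{Organization of the paper}
Section \ref{pre} collects the generic properties and the two perturbation lemmas that we quote. Section \ref{S-connect} proves a connecting lemma with precise control of its support. In Section \ref{S-cover} we state a local form of Theorem \ref{TheoC}, deduce Theorem \ref{TheoC} from it, and then prove it by means of entrance times. Theorems \ref{TheoA} and \ref{TheoB} are proved in Section \ref{S-AB}.

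\section{Preliminary}\label{pre}

\subsection{Notations}\label{notation}
Let $f\in\Diff$. An \emph{$\varepsilon$-pseudo-orbit} from $x$ to $y$ is a sequence $x=x_0,\dots,x_n=y$, with $n\ge1$, such that $d(f(x_i),x_{i+1})<\varepsilon$ for all $i<n$. We write $x\dashv y$ if there is one for every $\varepsilon>0$.

The \emph{chain recurrent set} is $R(f)=\{x:x\dashv x\}$. The \emph{chain class} of $x\in R(f)$ is
$$
C(x)=\{y: x\dashv y\ \text{and}\ y\dashv x\}.
$$
Chain classes are compact and invariant, they partition $R(f)$, and they are the same for $f$ and $f^{-1}$. Every connected subset of $R(f)$ lies in one class \cite{Co78}. If $p$ is a hyperbolic periodic point, then $p\dashv x$ for $x\in W^u(p)$, and $x\dashv p$ for $x\in W^s(p)$. In particular $H(p)\subset C(p)$.

A \emph{trapping region} is an open set $U$ with $f(\overline U)\subset U$. A \emph{quasi-attractor} is a chain class with a basis of neighborhoods that are trapping regions. Quasi-attractors are Lyapunov stable. We denote by $X(f)$ the set of points $y$ such that $\omega(y)$ is a quasi-attractor of $f$ and $\alpha(y)$ is a quasi-attractor of $f^{-1}$.

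On $\RR^d$ we use the maximum norm $|\cdot|$. A \emph{cube} is a closed ball for this norm. The side of a cube $P$ is $\ell(P)$, and $\lambda P$ is the concentric cube of side $\lambda\ell(P)$. When a chart $\varphi:V\to\RR^d$ is fixed, we identify $V$ with $\varphi(V)$.

\subsection{Generic properties}
The first item below combines the Kupka--Smale theorem, Pugh's general density theorem \cite{Pu67}, and \cite{BC04}. The other two are proved in \cite{BC04}, the last one building on \cite{MP02}.

\begin{proposition}\label{gen}
There is a residual set $\cR_0\subset\Diff$ such that for every $f\in\cR_0$:
\begin{enumerate}
\item\label{g1} all periodic points are hyperbolic, and they are dense in $\Omega(f)=R(f)$;
\item\label{g2} $C(p)=H(p)$ for every periodic point $p$;
\item\label{g3} $X(f)$ is residual in $M$.
\end{enumerate}
\end{proposition}

\subsection{Sealed periodic points}
Failure to be sealed is detected by a trapping region.

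\begin{lemma}\label{leak}
A hyperbolic periodic point $p$ is not sealed if and only if there is an open set $U$, with $p\notin\overline U$, satisfying one of the following:
\begin{itemize}
\item $U$ is a trapping region of $f$ and meets $W^u(p)$;
\item $U$ is a trapping region of $f^{-1}$ and meets $W^s(p)$.
\end{itemize}
\end{lemma}

\begin{proof}
By symmetry it is enough to treat $W^u(p)$. Suppose that $U$ is as in the first item, and take $x\in U\cap W^u(p)$. For small $\varepsilon$, every $\varepsilon$-pseudo-orbit starting at $x$ stays in $U$. Hence $x\notin C(p)$.

Conversely, let $x\in W^u(p)\setminus C(p)$. Since $p\dashv x$, the relation $x\dashv p$ fails. So for some $\varepsilon>0$, the set $U$ of endpoints of $\varepsilon$-pseudo-orbits starting at $x$ does not contain $p$. This set is open, and it contains both $f(x)\in W^u(p)$ and the $\varepsilon$-neighborhood of $f(U)$. Thus it is a trapping region meeting $W^u(p)$. If $p$ were in $\overline U$, it would be in $U$, being one of its own forward iterates.
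\end{proof}

The next statement is a standard Baire argument. Similar persistence results are used in \cite{ABD04,Po10}.

\begin{lemma}\label{baire}
There is a residual set $\cR\subset\cR_0$ such that every sealed periodic point of every $f\in\cR$ is robustly sealed.
\end{lemma}

\begin{proof}
For each $n\ge1$, consider the set of pairs $(f,p)\in\Diff\times M$ such that $p$ is a hyperbolic fixed point of $f^n$. This space is second countable, and the graphs of local continuations are open in it. So there are countably many continuations $g\mapsto p^i_g$, defined on open sets $\cU_i$, whose graphs contain all such pairs for all $n$.

Let $\mathcal L_i$ be the set of $g\in\cU_i$ for which $p^i_g$ is not sealed. Trapping regions persist under perturbation, and compact parts of invariant manifolds vary continuously. So $\mathcal L_i$ is open by Lemma \ref{leak}, and its boundary is closed and nowhere dense. Put $\cR=\cR_0\setminus\bigcup_i\partial\mathcal L_i$. If $f\in\cR\cap\cU_i$ and $p^i_f$ is sealed, then $f\notin\overline{\mathcal L_i}$, as required.
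\end{proof}

\subsection{Perturbation lemmas}
We quote two classical tools from the proof of the closing lemma \cite{Pu67,PR83}, in the form given in \cite[\S3.1]{AC12}.

\begin{lemma}[Elementary perturbation lemma]\label{elem}
For every $C^1$ neighborhood $\cV$ of the identity there are $\theta\in(0,1)$ and $r_0>0$ with the following property. Let $B(x_i,r_i)$ be finitely many pairwise disjoint balls with $r_i<r_0$, and let $x_i'\in B(x_i,\theta r_i)$. Then some $h\in\cV$ is the identity outside these balls and satisfies $h(x_i)=x_i'$ for all $i$.
\end{lemma}

If $P$ is a cube of a chart $V$ with $\frac32P\subset V$, we put
$$
\Delta_k(P)=d\Big(f^k\big(\tfrac54P\big),\ M\setminus f^k\big(\tfrac32P\big)\Big).
$$

\begin{lemma}[Pugh's algebraic lemma]\label{pugh}
For every $f\in\Diff$ and $\eta\in(0,1)$, there are $N\ge1$ and a covering of $M$ by charts $V$ with the following property. Let $P$ be a cube with $\frac32P\subset V$, and let $a,b\in P$. Then there are points $a_0=a,a_1,\dots,a_N=f^N(b)$ such that
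$$
a_k\in f^k\big(\tfrac54P\big)\quad\text{and}\quad d\big(a_k,f^{-1}(a_{k+1})\big)\le\eta\,\Delta_k(P),\qquad 0\le k<N.
$$
\end{lemma}

\section{Connecting pseudo-orbits in a cube}\label{S-connect}

Let $f\in\Diff$, and let $V$ be a chart centered at a point $z$. Given $\delta>0$, put
$$
Q_j=[-j\delta,j\delta]^d,\qquad j\ge0.
$$
In particular $Q_0=\{z\}$.

\begin{definition}\label{dchain}
Suppose that $j\ge1$ and $Q_j\subset V$. A \emph{$j$-chain} from $x_0$ to $x_n$ is a sequence $x_0,\dots,x_n$ in $M$, with $n\ge0$, such that for each $i<n$ the points $a=x_i$ and $b=f^{-1}(x_{i+1})$ either coincide or satisfy
$$
a,b\in Q_j,\qquad |a-b|\le3\delta.
$$
\end{definition}

This section shows that a $j$-chain can be turned into an orbit by a perturbation supported in the first iterates of $Q_{j+1}$.

\begin{theorem}\label{connect}
Let $\cU$ be a neighborhood of $f$ in $\Diff$, and let $z$ be a non-periodic point. There are $N\ge1$ and a chart $V$ centered at $z$, with $V,f(V),\dots,f^N(V)$ pairwise disjoint, such that the following holds for all $\delta>0$ and $j\ge1$ with $Q_{j+1}\subset V$.

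Let $x_0,\dots,x_n$ be a $j$-chain whose endpoints lie outside $\bigcup_{k=1}^{N-1}f^k(Q_{j+1})$. Then there are $g\in\cU$ and $m\ge0$ such that $g^m(x_0)=x_n$, and $g=f$ outside a compact subset of
$$
T_j=\bigcup_{k=0}^{N-1}f^k(\inte Q_{j+1}).
$$
\end{theorem}

Neither $N$ nor $V$ depends on $\delta$ or $j$, and the statement remains true when $V$ is shrunk.

\subsection{Reduction of Theorem \ref{connect}}
The perturbation boxes of \cite{BC04} are tiled by cubes with disjoint interiors, and each jump must stay in one tile. The jumps of a $j$-chain may be placed anywhere in $Q_j$, so we need cubes that overlap.

Two cubes $P,P'$ are \emph{neighbors} if $\frac32P\cap\frac32P'\ne\emptyset$. Let $B\ge1$ be an integer. A family $\cF$ of cubes is a \emph{$B$-cover} of an open set $O\subset\RR^d$ if:
\begin{itemize}
\item $\cF$ covers $O$, and $\frac32P\subset O$ for all $P\in\cF$;
\item each $P\in\cF$ has at most $B$ neighbors in $\cF$, itself included;
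\item $\ell(P')\le B\,\ell(P)$ whenever $P,P'\in\cF$ are neighbors.
\end{itemize}

\begin{lemma}\label{cover}
There is $B$, depending only on $d$, such that for all $\delta>0$ and $j\ge1$ the set $\inte Q_{j+1}$ has a $B$-cover $\cF$ with the following property. Any two points $a,b\in Q_j$ with $|a-b|\le3\delta$ lie in a common cube of $\cF$.
\end{lemma}

\begin{proposition}\label{short}
Let $f,\cU,z$ be as in Theorem \ref{connect}, and let $B\ge1$ be an integer. There are $N\ge1$ and a chart $V$ centered at $z$, with $V,f(V),\dots,f^N(V)$ pairwise disjoint, with the following property.

Let $\cF$ be a $B$-cover of an open set $O\subset V$. Let $x_0,\dots,x_n$ be a sequence with endpoints outside $\bigcup_{k=1}^{N-1}f^k(O)$, and suppose that for each $i<n$,
\begin{equation}\label{jumps}
x_i\ \text{and}\ f^{-1}(x_{i+1})\ \text{coincide or lie in a common cube of}\ \cF.
\end{equation}
Then there are $g\in\cU$ and $m\ge0$ such that $g^m(x_0)=x_n$, and $g=f$ outside a compact subset of $\bigcup_{k=0}^{N-1}f^k(O)$.
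\end{proposition}

\begin{proof}[Proof of Theorem \ref{connect}]
Take $B$ from Lemma \ref{cover}, and then $N$ and $V$ from Proposition \ref{short}. Every $j$-chain satisfies (\ref{jumps}) for the cover of $O=\inte Q_{j+1}$ given by the lemma. So the proposition applies.
\end{proof}

\subsection{Proof of Lemma \ref{cover}}
After rescaling we may take $\delta=1$. Put $O=\inte Q_{j+1}$. The family $\cF$ consists of cubes of two kinds.

The \emph{large} cubes are those contained in $Q_j$ that have side $\min\{\frac72,2j\}$ and vertices in $\frac12\ZZ^d$. For $j=1$ the only one is $Q_1$. For $j\ge2$, every subinterval of $[-j,j]$ of length at most $3$ lies in a subinterval of length $\frac72$ with endpoints in $\frac12\ZZ$. In both cases, any $a,b\in Q_j$ with $|a-b|\le3$ lie in a common large cube.

The \emph{small} cubes are the maximal ones among the dyadic cubes $P$ with $\ell(P)\le1$ and $3P\subset O$. They cover $O$ and have disjoint interiors.

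For $x\in O$, let $r(x)$ be the minimum of $1$ and the distance from $x$ to $\partial O$. We check that every $P\in\cF$ satisfies $\frac32P\subset O$ and
\begin{equation}\label{whitney}
\tfrac1{28}\,\ell(P)\le r(x)\le6\,\ell(P),\qquad x\in\tfrac32P.
\end{equation}
The cube $\frac32P$ extends beyond $P$ by $\ell(P)/4$. If $P$ is large, this is at most $\frac78$. So $\frac32P\subset O$ and $\frac18\le r(x)\le1$, while $2\le\ell(P)\le\frac72$.

If $P$ is small, then $3P\subset O$ gives $r(x)\ge\frac34\ell(P)$. The upper bound is clear when $\ell(P)=1$. When $\ell(P)<1$, let $\widehat P$ be the dyadic parent of $P$. By maximality $3\widehat P$ is not contained in $O$. It contains $x$ and has side $6\ell(P)$, so (\ref{whitney}) follows.

By (\ref{whitney}), the sides of two neighbors differ by a factor of at most $168$. So all neighbors of $P$ lie in a fixed dilate of $P$ and have volume comparable to that of $P$. Each point is interior to at most one small cube and at most $7^d$ large ones. Comparing volumes bounds the number of neighbors in terms of $d$.\hfill$\square$

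\subsection{Proof of Proposition \ref{short}}
We use the two rounds of shortcuts that go back to Hayashi \cite{Ha97}, as organized in \cite{BC04} and \cite[\S3.2]{AC12}. Since our cubes overlap, we give the whole argument.

\smallskip
\emph{Constants and chart.} Let $\theta$ and $r_0$ be given by Lemma \ref{elem} for $\cV=\{h:f\circ h\in\cU\}$. Put
$$
K=20B/\theta,\qquad \eta=K^{-2B}.
$$
Lemma \ref{pugh} gives $N$ and a chart $\varphi:V\to\RR^d$ containing $z$, which we translate so that $\varphi(z)=0$. Define norms on $\RR^d$ by $\|v\|_k=\|D_0(f^k\circ\varphi^{-1})v\|$. Since $z$ is not periodic, we can shrink $V$ so that:
\begin{itemize}
\item the sets $f^k(V)$, $0\le k\le N$, are pairwise disjoint and have diameter less than $r_0$;
\item $\frac12\|v-w\|_k\le d(f^k(v),f^k(w))\le2\|v-w\|_k$ for all $v,w\in V$ and $0\le k\le N$.
\end{itemize}
The number $\Delta_k(P)$ is the distance from $f^k(\frac54P)$ to the boundary of $f^k(\frac32P)$. So it is less than $r_0$, and it lies between $\frac12c_k\ell(P)$ and $2c_k\ell(P)$, where $c_k>0$ depends only on the norm $\|\cdot\|_k$. Hence
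\begin{equation}\label{compare}
\Delta_k(P')\le4B\,\Delta_k(P)\quad\text{for neighbors }P,P'\in\cF.
\end{equation}
Write $T=\bigcup_{k=0}^{N-1}f^k(O)$.

\smallskip
\emph{First shortcuts.} We may assume that $x_0,\dots,x_n$ is a shortest sequence satisfying (\ref{jumps}) with the given endpoints.

Call an index $i<n$ a \emph{visit} if $x_i\in O$. For each visit, choose a cube of $\cF$ containing both $x_i$ and $b_i=f^{-1}(x_{i+1})$. Different visits receive different cubes. Indeed, if $i<i'$ received the same one, then $x_0,\dots,x_i,x_{i'+1},\dots,x_n$ would be a shorter sequence satisfying (\ref{jumps}).

Jumps occur only in $O$, the sets $f^k(O)$ with $0\le k\le N$ are disjoint, and the endpoints avoid $f(O),\dots,f^{N-1}(O)$. It follows that each visit $i$ satisfies $i+N\le n$, and that $x_{i+k}=f^k(b_i)$ for $1\le k\le N$. It also follows that the indices $i+k$, with $i$ a visit and $0\le k<N$, are exactly the indices less than $n$ at which the sequence is in $T$. We call these indices \emph{active}, and we call $k$ the \emph{level} of $i+k$.

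For each visit $i$, replace $x_i,\dots,x_{i+N}$ by the sequence from $x_i$ to $f^N(b_i)$ that Lemma \ref{pugh} gives in the chosen cube. We obtain $y_0,\dots,y_n$, with the same endpoints and the following properties:
\begin{itemize}
\item if $i<n$ is not active, then $y_i\notin T$ and $y_{i+1}=f(y_i)$;
\item each active index $i$, of level $k$, has a cube $P_i\in\cF$ such that, with $\Delta(i)=\Delta_k(P_i)$,
$$
y_i\in f^k\big(\tfrac54P_i\big),\qquad d\big(y_i,f^{-1}(y_{i+1})\big)\le\eta\,\Delta(i);
$$
\item different active indices of the same level have different cubes.
\end{itemize}

\smallskip
\emph{Second shortcuts.} We now delete indices until the remaining jumps can be made in disjoint balls. At each stage we have a set $I\subset\{0,\dots,n\}$ containing $0$ and $n$. For $i\in I\setminus\{n\}$, let $i^+$ be the next element of $I$, and put
$$
e_i=d\big(y_i,f^{-1}(y_{i^+})\big).
$$
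We maintain two properties.
\begin{enumerate}
\item[(a)] If $i\in I\setminus\{n\}$ is not active, then $i^+=i+1$.
\item[(b)] Each active $i\in I$ has a set $G_i\ni i$ of active indices of the same level, not necessarily in $I$. These sets are pairwise disjoint, $\#G_i\le B$, and
\begin{equation}\label{group}
\max\Big\{e_i,\ \max_{l\in G_i}d(y_i,y_l)\Big\}\le\eta K^{\#G_i-1}\Delta(i).
\end{equation}
\end{enumerate}
They hold at the start, with $I=\{0,\dots,n\}$ and $G_i=\{i\}$.

For an active $i\in I$ of level $k$, let $S_i$ be the closed ball of radius $2e_i/\theta$ about $y_i$. It may be a single point. By (\ref{group}) and the choice of $\eta$, its radius is less than $\Delta(i)$. Thus
\begin{equation}\label{inside}
S_i\subset f^k\big(\tfrac32P_i\big)\subset f^k(O).
\end{equation}

Suppose that $S_i\cap S_{i'}\ne\emptyset$ for two active indices $i<i'$ in $I$. By (\ref{inside}) they have the same level $k$, and $P_i,P_{i'}$ are neighbors. Delete from $I$ all indices in $(i,i']$, and replace $G_i$ by $G=G_i\cup G_{i'}$. The only remaining index whose successor changes is $i$, and its new successor is the old successor of $i'$. So (a) is preserved, and we need to check (b) only for $i$.

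Put $s=\#G=\#G_i+\#G_{i'}\le2B$ and $E=4B\eta K^{s-2}\Delta(i)$. By (\ref{compare}), the left sides of (\ref{group}) for $i$ and $i'$ were both at most $E$ before the deletion. Since the two balls meet, $d(y_i,y_{i'})\le4E/\theta$. Hence the new value of $e_i$, and every distance $d(y_i,y_l)$ with $l\in G$, is at most
$$
\frac{4E}{\theta}+E\le\frac{5E}{\theta}=\eta K^{s-1}\Delta(i).
$$
This is (\ref{group}). As $s\le2B$, the bound is also less than $\Delta(i)$. So $y_l\in f^k(\frac32P_i)$ for every $l\in G$, which makes $P_l$ a neighbor of $P_i$. These cubes are distinct, so in fact $s\le B$, and (b) is preserved.

\smallskip
\emph{The perturbation.} Each deletion reduces $I$, so the process ends, and then the sets $S_i$ are pairwise disjoint. Apply Lemma \ref{elem} to those of positive radius. We get $h\in\cV$, equal to the identity outside their union, with $h(y_i)=f^{-1}(y_{i^+})$ whenever $i\in I$ is active and $e_i>0$.

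For any other $i\in I\setminus\{n\}$ we have $f(y_i)=y_{i^+}$, and $y_i$ lies outside these balls: either $S_i=\{y_i\}$ or $y_i\notin T$. Therefore $g=f\circ h\in\cU$ maps $y_i$ to $y_{i^+}$ for all $i\in I\setminus\{n\}$. By (\ref{inside}), $g=f$ outside the compact set $\bigcup_iS_i\subset T$.\hfill$\square$

\section{From entrance to covering}\label{S-cover}

The following local form of Theorem \ref{TheoC} is the core of the paper.

\begin{theorem}\label{local}
Let $f\in\Diff$ be such that $X(f)$ is dense in $M$, and let $p$ be a robustly sealed hyperbolic periodic point. Then every non-periodic point of $H(p)$ lies in the interior of $C(p)$.
\end{theorem}

We first explain how it gives Theorem \ref{TheoC}. Its proof occupies \S\ref{entr} and \S\ref{plocal}.

\subsection{Proof of Theorem \ref{TheoC}}

\begin{corollary}\label{whole}
If $f\in\cR_0$ and $p$ is a robustly sealed periodic point, then $H(p)=C(p)=M$.
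\end{corollary}

\begin{proof}
By Proposition \ref{gen}, $H(p)=C(p)$ and Theorem \ref{local} applies. So the boundary $\partial H(p)$ consists of periodic points. These are hyperbolic, so there are only countably many. Since $d\ge2$, the set $M\setminus\partial H(p)$ is connected. It is the disjoint union of the open sets $\inte H(p)$ and $M\setminus H(p)$, so one of them is empty.

At least one of $W^s(p)$ and $W^u(p)$ has positive dimension, and so contains a non-periodic point. This point belongs to $C(p)=H(p)$ because $p$ is sealed. By Theorem \ref{local} it lies in $\inte H(p)$. Hence $M\setminus H(p)$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoC}]
Let $p$ be robustly sealed for $f$, and let $\varepsilon>0$. Choose $g\in\cR_0$ so close to $f$ that $p_g$ is robustly sealed and $d(f(x),g(x))<\varepsilon/2$ for all $x$. By Corollary \ref{whole}, any two points of $M$ are joined by an $\varepsilon/2$-pseudo-orbit of $g$. This is an $\varepsilon$-pseudo-orbit of $f$.
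\end{proof}

\subsection{Entrance times}\label{entr}
For the rest of this section, let $f$ and $p$ be as in Theorem \ref{local}, and let $z\in H(p)$ be non-periodic. Fix a neighborhood $\cU$ of $f$ on which the continuation $p_g$ is defined and sealed.

Let $N$ and $V$ be given by Theorem \ref{connect} for $\cU$ and $z$. We shrink $V$ so that the closure of $\bigcup_{k=0}^Nf^k(V)$ misses the orbit of $p$. Every $g$ produced by Theorem \ref{connect} then agrees with $f$ near this orbit, and so $p_g=p$.

We call $n\ge1$ a \emph{forward entrance time} of a point $y$ in a set $Q$ if $f^n(y)\in Q$, and a \emph{backward entrance time} if $f^{-n}(y)\in Q$.

\begin{proposition}\label{entrance}
Let $\delta>0$ and $j\ge1$ satisfy $Q_{j+1}\subset V$, and let $y\in X(f)\cap Q_j$.
\begin{enumerate}
\item\label{e1} If there is a $j$-chain from a point of $W^u(p)$ to $f(y)$, then $y$ has a forward entrance time in $Q_{j+1}$.
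\item\label{e2} If there is a $j$-chain from $y$ to a point of $W^s(p)$, then $y$ has a backward entrance time in $Q_{j+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(\ref{e1}) Prolong the chain along orbits of $f$ in both directions. We may then assume that it ends at $f^N(y)$, and that it starts at a point $x_0\in W^u(p)$ whose backward orbit, $x_0$ included, avoids $\bigcup_{k=0}^Nf^k(V)$.

Theorem \ref{connect} gives $g\in\cU$, equal to $f$ outside a compact set $S\subset T_j$, such that $f^N(y)$ is on the $g$-orbit of $x_0$. The backward orbit of $x_0$ is the same for $f$ and $g$. So $f^N(y)$ belongs to the unstable manifold of the orbit of $p$ for $g$.

Suppose that $y$ has no forward entrance time in $Q_{j+1}$. Then $f^n(y)\notin T_j$ for all $n\ge N$. Hence the forward orbit of $f^N(y)$ is the same for $f$ and $g$, and its limit set $\omega(y)$ is disjoint from the open set $T_j$. Since $z\in C(p)\cap T_j$, the chain class $\omega(y)$ of $f$ is different from $C(p)$, and so does not contain $p$.

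As $\omega(y)$ is a quasi-attractor of $f$, it lies in a trapping region $U$ of $f$ with $\overline U\cap(S\cup\{p\})=\emptyset$. Since $g=f$ on $\overline U$, this is also a trapping region of $g$. The forward $g$-orbit of $f^N(y)$ enters it. By Lemma \ref{leak}, $p$ is not sealed for $g$, contrary to the choice of $\cU$.

\smallskip
(\ref{e2}) Prolong the chain until it ends at a point of $W^s(p)$ whose forward orbit, the point itself included, avoids $\bigcup_{k=0}^Nf^k(V)$. Its initial point $y$ is in $V$, hence outside $f^k(V)$ for $1\le k<N$. So Theorem \ref{connect} applies. It gives $g\in\cU$, equal to $f$ outside a compact set $S\subset T_j$, such that $y$ belongs to the stable manifold of the orbit of $p$ for $g$.

Suppose that $y$ has no backward entrance time in $Q_{j+1}$. Then $f^{-n}(y)\notin T_j$ for all $n\ge1$, so $y$ has the same backward orbit for $f$ and $g$. The invariant set $\alpha(y)$ is disjoint from $T_j$, and therefore from $f(S)$. As before, it does not contain $p$.

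Choose a trapping region $U\supset\alpha(y)$ of $f^{-1}$ with $\overline U\cap(f(S)\cup\{p\})=\emptyset$. Since $g^{-1}=f^{-1}$ outside $f(S)$, it is a trapping region of $g^{-1}$. The backward $g$-orbit of $y$ enters it, and Lemma \ref{leak} again gives a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{local}}\label{plocal}
Given $\delta>0$ and $j\ge1$ with $Q_j\subset V$, define the sets of \emph{arrival} and \emph{departure} points
\begin{align*}
A_j&=\{a\in V:\ \text{there is a $j$-chain from a point of $W^u(p)$ to $a$}\},\\
D_j&=\{b\in V:\ \text{there is a $j$-chain from $f(b)$ to a point of $W^s(p)$}\}.
\end{align*}
These sets are defined by $f$ alone. Perturbations served only to prove Proposition \ref{entrance}, and we never compose two of them.

\begin{claim}
For all $\delta>0$ and $j\ge1$ with $Q_j\subset V$, we have
$$
Q_{j-1}\subset\overline{A_j}\cap\overline{D_j}.
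$$
\end{claim}

\begin{proof}[Proof of Theorem \ref{local}, assuming the Claim]
Fix $\rho>0$ with $[-\rho,\rho]^d\subset V$. We show that the neighborhood $(-\rho,\rho)^d$ of $z$ is contained in $C(p)$.

Let $y\in(-\rho,\rho)^d$ and $\varepsilon>0$. Take $\delta=\rho/j$, so that $Q_j=[-\rho,\rho]^d$. For $j$ large we have $y\in Q_{j-1}$. By uniform continuity, for $j$ large every $j$-chain also satisfies $d(f(x_i),x_{i+1})<\varepsilon/2$ at each step.

By the Claim, there are $a\in A_j$ and $b\in D_j$ with $d(a,y)<\varepsilon/2$ and $d(f(y),f(b))<\varepsilon$. Since $p\dashv x$ for every $x\in W^u(p)$, there is an $\varepsilon/2$-pseudo-orbit from $p$ to $a$. Replacing its last point by $y$ gives an $\varepsilon$-pseudo-orbit from $p$ to $y$. Likewise there is an $\varepsilon/2$-pseudo-orbit from $f(b)$ to $p$, and placing $y$ in front of it gives an $\varepsilon$-pseudo-orbit from $y$ to $p$. As $\varepsilon$ is arbitrary, $y\in C(p)$.
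\end{proof}

\begin{proof}[Proof of the Claim]
Fix $\delta$ and argue by induction on $j$. Chains with a single point show that $W^u(p)\cap V\subset A_1$ and $W^s(p)\cap V\subset D_1$. Since $Q_0=\{z\}$ and $z\in H(p)$, the case $j=1$ holds.

Assume the statement for $j$, and suppose that $Q_{j+1}\subset V$. Every $w\in Q_{j+1}$ is within $2\delta$ of a point of $Q_{j-1}$. By the induction hypothesis, that point is within $\delta/2$ of both $A_j$ and $D_j$. This gives the capture property: for each $w\in Q_{j+1}$ there are points
\begin{equation}\label{capture}
a(w)\in A_j\cap Q_j\quad\text{and}\quad b(w)\in D_j\cap Q_j
\end{equation}
at distance at most $3\delta$ from $w$.

Let $y\in X(f)\cap Q_j$. We show that $y\in D_{j+1}\cap A_{j+1}$.

\smallskip
Take a $j$-chain from $W^u(p)$ to $a(y)$, and append the point $f(y)$. The new jump is between $a(y)$ and $y$, so by (\ref{capture}) this is still a $j$-chain. By Proposition \ref{entrance}(\ref{e1}), there is $n\ge1$ with $w=f^n(y)\in Q_{j+1}$. Consider the sequence
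$$
f(y),\ \dots,\ f^n(y)=w,\ f(b(w)),
$$
continued by a $j$-chain from $f(b(w))$ to $W^s(p)$. The only new jump is between $w$ and $b(w)$, so this is a $(j+1)$-chain. Hence $y\in D_{j+1}$.

\smallskip
Next take a $j$-chain from $f(b(y))$ to $W^s(p)$, and place $y$ in front of it. The new jump is between $y$ and $b(y)$, so this is again a $j$-chain. By Proposition \ref{entrance}(\ref{e2}), there is $n'\ge1$ with $w'=f^{-n'}(y)\in Q_{j+1}$. Take a $j$-chain from $W^u(p)$ to $a(w')$, and continue it by
$$
f(w'),\ \dots,\ f^{n'}(w')=y.
$$
The only new jump is between $a(w')$ and $w'$, so this is a $(j+1)$-chain. Hence $y\in A_{j+1}$.

\smallskip
Since $X(f)$ is dense in $M$, the set $X(f)\cap Q_j$ is dense in $Q_j$. Therefore $Q_j\subset\overline{A_{j+1}}\cap\overline{D_{j+1}}$, which completes the induction.
\end{proof}

\section{Proofs of Theorems \ref{TheoA} and \ref{TheoB}}\label{S-AB}

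In both theorems we take the residual set $\cR$ of Lemma \ref{baire}.

\begin{proof}[Proof of Theorem \ref{TheoB}]
Let $f\in\cR$, and let $p$ be a periodic point. By Proposition \ref{gen}, $p$ is hyperbolic and $H(p)=C(p)$.

Clearly (1) implies (2). Both basins contain $H(p)$, so (2) implies (3).

Assume (3). Since $X(f)$ is residual, it contains a point $y$ with $\omega(y)\subset H(p)$. Both sets are chain classes, so they are equal, and $H(p)$ is a quasi-attractor of $f$. The backward basin shows in the same way that it is a quasi-attractor of $f^{-1}$. This gives (4).

Assume (4). A point of $W^u(p)$ is a forward iterate of points arbitrarily close to $H(p)$. By Lyapunov stability it lies in every neighborhood of $H(p)$, hence in $H(p)$. The same argument for $f^{-1}$ applies to $W^s(p)$. This gives (5).

Finally, (5) says that $p$ is sealed. By Lemma \ref{baire} it is robustly sealed, and Corollary \ref{whole} gives (1).
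\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoA}]
Let $f\in\cR$, and suppose that the closed set $\Omega(f)$ is not nowhere dense. Then it contains an open ball $W$. By Proposition \ref{gen}(\ref{g1}), $W\subset R(f)$ and $W$ contains a periodic point $p$. Being connected, $W$ lies in one chain class, which is $C(p)=H(p)$. So $H(p)$ has non-empty interior, and Theorem \ref{TheoB} gives $H(p)=M$. Homoclinic classes are transitive, so $f$ is transitive.
\end{proof}

\end{document}
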